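\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath,times}
\usepackage[paper=a4paper,margin=2.5cm]{geometry}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BB}{\mathbb B}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\DC}{\mathcal C_N}
\newcommand{\One}{\vec{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The threshold for chaos in $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, in a mixed $p$-spin model without external field, Gaussian noise of variance $t_N$ makes the ground state chaotic if and only if $Nt_N\to\infty$. When there is no $2$-spin term, and in particular for every pure $p$-spin model with $p\ge3$, we prove that the variance of the ground state energy is of order one. The proofs do not use the Parisi formula.
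\end{abstract}

\section{Introduction}

We study the ground state of the mixed $p$-spin model on $\DC=\{-1,1\}^N$. The model is specified by a series
$$
\xi(r)=\sum_{p\ge2}c_p^2r^p,\qquad c_p\ge0,\quad \xi(1)=1,
$$
on which we impose the customary summability condition $\xi(2)<\infty$. For $u\in\RR^N$ put
$$
\JJ(u)=\bigoplus_{p\ge2}\frac{c_p}{N^{(p-1)/2}}\,u^{\otimes p}\in\HH=\bigoplus_{p\ge2}(\RR^N)^{\otimes p},
$$
so that $\ip{\JJ(u)}{\JJ(v)}=N\xi(\ip uv/N)$. The Hamiltonian is $H(u;g)=\ip{\JJ(u)}{g}$, where $g$ has independent standard Gaussian entries. The case $\xi(r)=r^2$ is the Sherrington--Kirkpatrick (SK) model. The ground state energy and the ground state are
$$
f_N(g)=\max_{\sigma\in\DC}H(\sigma;g),\qquad \sigma^*(g)=\arg\max_{\sigma\in\DC}H(\sigma;g).
$$
The maximizer is almost surely unique, except for a global sign when $\xi$ is even. In that case we choose the sign by a fair coin. With $g'$ an independent copy of $g$, let $g^t=e^{-t}g+\sqrt{1-e^{-2t}}\,g'$ and
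$$
R_t=\tfrac1N\ip{\sigma^*(g)}{\sigma^*(g^t)},\qquad \varphi_N(t)=\EE\,\xi(R_t).
$$
Eldan \cite{Eld} proved that the model is \emph{chaotic}: $\varphi_N(t_N)\to0$ for some sequence $t_N\to0$. His proof gives no information about this sequence. The question addressed here is:

\medskip
\emph{How much noise does it take to move the ground state?}
\medskip

\noindent Our main theorem identifies the sequences that work.

\begin{theorem}\label{thm:main}
For every $\xi$ and every sequence $t_N>0$, the following are equivalent:
$$
\text{\rm(i) } Nt_N\to\infty;\qquad \text{\rm(ii) } \varphi_N(t_N)\to0;\qquad \text{\rm(iii) } \EE|R_{t_N}|\to0 .
$$
\end{theorem}

Whether chaos holds in the stronger form (iii) in the presence of odd interactions was left open in \cite{Eld}.

Chaos is equivalent to \emph{superconcentration}, the bound $\Var f_N(g)=o(N)$; see \cite{Cha08}. In the absence of a $2$-spin term we find the true order of the variance.

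\begin{theorem}\label{thm:var}
If $c_2=0$, there are constants $c,C>0$, depending only on $\xi$, such that for all $N$,
$$
c\le\Var f_N(g)\le C\qquad\text{and}\qquad \EE\,e^{c(f_N(g)-\EE f_N(g))}\le C .
$$
\end{theorem}

For other mixtures the same argument gives a power saving.

\begin{theorem}\label{thm:poly}
If $\xi(r)\not\equiv r^2$, there are $\alpha,C>0$, depending only on $\xi$, such that
$$
\Var f_N(g)\le CN^{1-\alpha}\qquad\text{and}\qquad\varphi_N(t)\le C(Nt)^{-\alpha}\quad(0<t\le1).
$$
\end{theorem}

\begin{remark}
Aronow and Lopatto \cite{AL} proved that $cN^{4/15}\le\Var f_N(g)\le CN^{7/15}$ for the SK model. So a power saving holds for every mixture, and the hypothesis $c_2=0$ cannot be dropped from Theorem~\ref{thm:var}. Our exponent $\alpha$ is not meant to be sharp. We do not determine the order of the variance when $c_2>0$; for the SK ground state it is predicted to be $N^{1/3}$.
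\end{remark}

\subsection{History and related work}

Chaos in spin glasses was predicted in the physics literature, notably by Bray and Moore \cite{BM}. Chatterjee \cite{Cha08,Cha09} connected it to superconcentration. He proved it at positive temperature, along with the bound $O(N/\log N)$ for the variance of the SK free energy. At zero temperature, Chen, Handschy and Lerman \cite{CHL} established chaos and the bound $o(N)$ for even mixtures, and Eldan \cite{Eld} extended both to all mixtures. These two proofs rest on the Parisi formula and give no rate.

Much more is now known about the SK model. The bound of \cite{AL} quoted above comes from a quantitative Parisi formula. Through \eqref{eq:cov} below, it implies chaos of the SK ground state for $t_N\gg N^{-8/15}$. A recent preprint \cite{OAI} obtains the order $N^{1/3}$ for the variance of the SK free energy at each fixed low positive temperature. Even this order, if known for the ground state, would give chaos through \eqref{eq:cov} only for $t_N\gg N^{-2/3}$. To our knowledge, Theorem~\ref{thm:main} is new for every mixture including SK, and $o(N)$ was the best variance bound for the models in Theorems~\ref{thm:var} and~\ref{thm:poly}. For the \emph{spherical} pure $p$-spin model, fluctuations of order one were proved by Subag and Zeitouni \cite{SZ} by counting critical points.

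\subsection{Proof sketch}

We reveal the disorder along a Brownian motion and tilt its law by $e^{\lambda f_N}$, with $\lambda$ a small constant. By a convexity theorem of Chen \cite{Chen}, it suffices to bound overlaps under the tilted law. Under this law, an It\^o isometry shows that the conditional covariance of $\JJ(\sigma^*)$ is macroscopic only for a total time $O(1/N)$. At all other times the conditional law of the ground state is a ``pure state'', described by a magnetization $u\in[-1,1]^N$. The main task is to show that $u$ cannot be macroscopic.

Suppose that it is. We compute the energy $H(u)$ in two ways.
\begin{enumerate}
\item Single out a few spins. By convexity and symmetry, their magnetizations are ordered in the same way as their Gaussian cavity fields. After an integration by parts, this shows that $H(u)$ attains the replica symmetric upper bound for vectors with the empirical distribution of $u$.
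\item No vector attains that bound. Slepian's lemma, applied to exponential moments, improves it by a multiple of $N$. The gain comes from the Poincar\'e inequality for \emph{even} functions, which is where the absence of a field enters.
\end{enumerate}
This contradiction proves Theorems~\ref{thm:main} and~\ref{thm:poly}. For Theorem~\ref{thm:var} we must also exclude small overlaps, and we do so with a quantitative form of Eldan's convex domination argument.

Several ingredients are borrowed. The tilt, Chen's theorem and the comparison of a Hessian with a conditional covariance also appear in \cite{AL}. The isometry argument is that of stochastic localization \cite{Eld2}. The use of exponential moments in Slepian's lemma is the first step of Guerra's bound \cite{Gue}; see also \cite{Sto}. The index swap in Lemma~\ref{lem:pure} is in the spirit of the product test of \cite{HM}.

\section{Preliminaries}

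We write $f=f_N$, and $H(u)$ for $H(u;x)$ when the disorder $x$ is understood. Among the indices $p$ with $c_p>0$, let $p_0$ be the least one, $p_1$ the least one that is at least $3$ (if any), and $p_*$ the least odd one, with $p_*=p_0$ if $\xi$ is even. Constants $c,C>0$ depend only on these indices, on lower bounds for their coefficients, and on an upper bound for $\xi(2)$. For fixed $N$, the ground state and its energy are limits of those of the truncated and renormalized mixtures. All our estimates are nonasymptotic, so we may assume that $\xi$ is a polynomial and that $\HH$ is finite dimensional. We denote by $\gamma$ the standard Gaussian measure on $\HH$, and by $\|\cdot\|$ the Hilbert--Schmidt norm.

Since $\nabla f=\JJ(\sigma^*)$ almost everywhere, the Hermite expansion shows that $\varphi_N(t)$ is a convex combination of the functions $e^{-\ell t}$, $\ell\ge0$. Hence it is nonincreasing and log-convex. The same expansion gives (see \cite{Cha08})
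\begin{equation}\label{eq:cov}
\Var f(g)-\Cov\bigl(f(g),f(g^t)\bigr)=N\int_0^te^{-r}\varphi_N(r)\,dr\ \ge\ N(1-e^{-t})\varphi_N(t).
\end{equation}

Signed permutations $\pi$ of the coordinates of $\RR^N$ act orthogonally on $\HH$, with $\JJ(\pi u)=\pi\JJ(u)$. We call an object \emph{invariant} if this action preserves it. For $S\subset[N]$, let $P_S$ be the projection onto the tensor entries having at least one index in $S$, and let $P_k=P_{\{k\}}$. Then $|P_k\JJ(\sigma)|^2\le\xi'(1)$ for $\sigma\in\DC$. Also $\sum_kP_k\preceq p\,\mathrm{Id}$ on the $p$-th summand of $\HH$. Put $q(u)=|u|^2/N$ and $\BB=\{u:q(u)\le3/2\}$.

\begin{lemma}\label{lem:J}
\begin{enumerate}
\item[(a)] On $\BB$, the derivative $D^j\JJ$ has operator norm at most $CN^{(1-j)/2}$ for $j=0,1,2$. With $q=q(u)$, we have $\ip{\partial_k\JJ(u)}{\partial_l\JJ(u)}=\xi'(q)\delta_{kl}+\xi''(q)u_ku_l/N$.
\item[(b)] For $u,v\in\BB$ there is a sign $\varsigma$ such that $\JJ(\varsigma u)=\JJ(u)$ and $|\varsigma u-v|\le Cq(v)^{-C}|\JJ(u)-\JJ(v)|$.
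\item[(c)] For $\kappa\le3$, $\ \EE\sup\{H(u;g)-H(v;g):u,v\in\BB,\ |u-v|\le\kappa\sqrt N\}\le C\kappa N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows by differentiating. For (b), let $p=p_*$ and let $\omega$ be the cosine of the angle between $\varsigma u$ and $v$. Take $\varsigma=1$ if $p$ is odd, and choose $\varsigma$ so that $\omega\ge0$ otherwise. Then $1-\omega^p\ge(1-\omega)/2$, so
$$
|u^{\otimes p}-v^{\otimes p}|^2=(|u|^p-|v|^p)^2+2|u|^p|v|^p(1-\omega^p)\ge c|v|^{2p-2}|\varsigma u-v|^2 .
$$
For (c), write $u=v+w$. By (a), the increments of $(v,w)\mapsto\JJ(v+w)-\JJ(v)$ have norm at most $C|w-w'|+C\kappa|v-v'|$. Now apply the Sudakov--Fernique inequality.
\end{proof}

We also use two standard inequalities. Gaussian concentration and the logarithmic Sobolev inequality imply that, for a probability measure $\rho=\varrho\gamma$ and an $L$-Lipschitz function $F$,
\begin{equation}\label{eq:ent}
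\EE_\rho(F-\EE_\gamma F)^2\le CL^2\bigl(1+\EE_\rho|\nabla\log\varrho|^2\bigr).
\end{equation}
The Maurey--Pisier inequality \cite{Pis} states that, for smooth $F$ with values in a Euclidean space,
\begin{equation}\label{eq:pisier}
\EE_\gamma|F-\EE_\gamma F|\le\tfrac\pi2\,\EE_\gamma\|DF\| .
\end{equation}

\subsection{A reduction to a tilted measure}

Let $(B_s)_{s\le1}$ be a standard Brownian motion in $\HH$. Fix $\lambda\in(0,1]$ and $s_0\in[0,1)$, and set
$$
X_s(x)=\frac1\lambda\log\EE\,e^{\lambda f(x+B_1-B_s)},\qquad \frac{d\PP_\lambda}{d\PP}=e^{\lambda f(B_1)-\lambda X_{s_0}(B_{s_0})} .
$$
For $s\in[s_0,1)$, let $\nu_{s,x}$ be the law of $\sigma^*(B_1)$ under $\PP_\lambda$ given $B_s=x$. Let $M_s$ and $\Sigma_s$ be the mean and the covariance of $\JJ(\sigma)$ under $\nu_{s,B_s}$. Put $A_s=\nabla^2X_s(B_s)$ and $Q_s=|M_s|^2/N\in[0,1]$.

\begin{lemma}\label{lem:tilt}
\begin{enumerate}
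\item[(a)] $X_s$ is smooth, convex and invariant, with bounded first and second derivatives. Moreover, $M_s=\nabla X_s(B_s)$, $A_s\succeq\lambda\Sigma_s$, and $\EE_\lambda\int_{s_0}^1\|A_s\|^2ds\le N$.
\item[(b)] For $s>s_0$, the law of $B_s/\sqrt s$ under $\PP_\lambda$ is $\varrho_0\gamma$, where $\varrho_0$ is invariant, $|\nabla\log\varrho_0|\le2\lambda\sqrt N$ and $|P_k\nabla\log\varrho_0|\le C\lambda$.
\item[(c)] Let $V=N\int_{s_0}^1\EE_\lambda Q_s\,ds$ and $e^{-t}=s_0$. Then $N(1-e^{-t})\varphi_N(t)\le V$. If $s_0=0$, then $\Var f(g)\le V$ and $\log\EE e^{\lambda(f(g)-\EE f(g))}\le\lambda^2V/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $f$ is replaced by a smooth convex approximation, then $\nabla X_s$ is the tilted mean of $\nabla f$. Likewise $\nabla^2X_s$ is $\lambda$ times the tilted covariance of $\nabla f$, plus the tilted mean of $\nabla^2f\succeq0$. Pass to the limit. By Girsanov's theorem, $dB_s=\lambda M_sds+dW_s$ on $[s_0,1]$, where $W$ is a $\PP_\lambda$-Brownian motion. The martingale $M_s$ satisfies $dM_s=A_sdW_s$ and $|M_s|^2\le N$, which gives the last claim.

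(b) Relative to its Gaussian law, $B_s$ has density $e^{\lambda X_s(x)}\,\EE e^{-\lambda X_{s_0}(s_0x/s+G)}$, where $G$ is the value of a Brownian bridge. The logarithmic gradient is $\lambda(V_1-s_0V_2/s)$, with $V_1,V_2$ in the convex hull of $\JJ(\DC)$.

(c) Condition on $B_{s_0}$ and regard $L(\lambda)=X_{s_0}(B_{s_0})$ as a function of $\lambda$. Chen's theorem \cite{Chen} says that $\lambda\mapsto\lambda^{-1}\log\EE e^{\lambda F(g)}$ is convex whenever $F$ is convex and Lipschitz. Thus $L$ is convex. Now $2L'(0)=\Var(f(B_1)\mid B_{s_0})$. Also $\lambda^2L'(\lambda)$ is the relative entropy of the conditional tilted law, so $2\EE L'(\lambda)=V$ by Girsanov's theorem. The left side of \eqref{eq:cov} equals $\EE\Var(f(B_1)\mid B_{s_0})$. The claims therefore follow from $L'(0)\le L'(\lambda)$ and $L(\lambda)-L(0)\le\lambda L'(\lambda)$.
\end{proof}

The core of the paper is the following estimate, proved in Section~\ref{sec:key}.

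\begin{proposition}\label{prop:key}
For every $\delta\in(0,1)$ there is $\eta=\eta(\delta)\in(0,1)$ such that, with $\lambda=\eta$, for all $N$ and $s_0$,
$$
\int_{s_0}^1\PP_\lambda(Q_s\ge\delta)\,ds\le\frac1{\eta^4N}.
$$
If $\xi(r)\not\equiv r^2$, one can take $\eta\ge c\delta^C$.
\end{proposition}

\subsection{Pure states}

\begin{lemma}\label{lem:pure}
Let $\sigma$ be a random point of $\DC$, and let $\JJ(\sigma)$ have mean $M$ and covariance $\Sigma$. If $|M|^2\ge\delta N/2$, there is $u\in[-1,1]^N$ with $|M-\JJ(u)|\le C\delta^{-C}(\|\Sigma\|/N)^c\sqrt N$.
\end{lemma}

\begin{proof}
Call a quantity \emph{small} if it is at most $C\delta^{-C}(\|\Sigma\|/N)^c$. Let $R$ be the overlap of $\sigma$ with an independent copy. For independent, identically distributed vectors $Y,Y'$,
\begin{equation}\label{eq:pair}
\Var\ip Y{Y'}=\|\Cov Y\|^2+2\ip{\EE Y}{\Cov(Y)\,\EE Y}.
\end{equation}
Take $Y=\sigma^{\otimes p}/N^{p/2}$ with $p=p_*$. Then $\Var(R^p)$ is small. Let $q=(\EE R^p)^{1/p}\ge0$. If $p$ is odd, it follows that $\EE|R-q|$ is small. Then $u=\EE\sigma$ works, because
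$$
\tfrac1N|M-\JJ(u)|^2=\EE\xi(R)-2\EE\xi(\EE[R\mid\sigma])+\xi(\EE R)\le4\xi'(1)\,\EE|R-q| .
$$

If $\xi$ is even, we only know that $\EE\bigl||R|-q\bigr|$ is small. Let $K=\EE\sigma^{\otimes2}/N$, so that $\tr K=1$ and $\tr K^2=\EE R^2\ge\delta/2$. Let $T=\EE\sigma^{\otimes4}/N^2$. By \eqref{eq:pair}, $\|T-K\otimes K\|^2\le\Var(R^2)$ is small. Swapping the two middle indices preserves $T$. It moves $K\otimes K$ by a squared distance of $2(\tr K^2)^2-2\tr K^4$, so this quantity is small. Hence the top eigenvalue $\kappa\ge\delta/2$ of $K$ is at least $q$, up to a small error.

Let $e$ be a unit top eigenvector and $\ell=\ip\sigma e/\sqrt N$. Then $\EE\ell^2=\kappa$ and $\EE\ell^4-\kappa^2\le\|T-K\otimes K\|$. By H\"older's inequality, $(\EE|\ell|)^2\ge\kappa^3/\EE\ell^4$, which is at least $q$ up to a small error. Replace $\sigma$ by $-\sigma$ whenever $\ell<0$. This changes neither $\JJ(\sigma)$ nor $|R|$, and now $\EE R\ge(\EE|\ell|)^2$. So $\EE(|R|-R)$ is small, hence so is $\EE|R-q|$, and we conclude as before.
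\end{proof}

\subsection{The replica symmetric bound is never attained}

Let $z$ be a standard Gaussian variable. For $u\in[-1,1]^N$, let $\psi_u$ be the even convex function with $\psi_u(0)=0$ such that $|\psi_u'(z)|$ has the empirical distribution of $|u_1|,\dots,|u_N|$. Put
$$
w(u)=\EE[z\psi_u'(z)],\qquad U=\{u\in[-1,1]^N:\ \xi(q(u))\ge\delta/4\}.
$$
Thus $w(u)$ is the integral of the product of the quantile functions of $|z|$ and of $(|u_i|)_i$. On $U$, both $q(u)$ and $\xi'(q(u))$ are at least $\delta/4$.

\begin{lemma}\label{lem:rs}
There is $b=b(\delta)>0$, with $b\ge c\delta^C$ if $\xi(r)\not\equiv r^2$, such that
$$
\EE\sup_{u\in U}\Bigl(H(u;g)-N\sqrt{\xi'(q(u))}\,w(u)\Bigr)\le-bN+CN^{7/8}.
$$
\end{lemma}

\begin{proof}
Fix $u\in U$ and let $O$ be its orbit under signed permutations. Write $q=q(u)$, $w=w(u)$, $\psi=\psi_u$, $a=\sqrt{\xi'(q)}$ and $\theta=q\xi'(q)-\xi(q)$. Let $z_0,\dots,z_N$ be independent standard Gaussians. For $|r|\le q$ we have $\xi(r)+\theta\ge\xi'(q)r$, with equality at $r=q$. By Slepian's lemma, $\max_OH+\sqrt{N\theta}\,z_0$ is stochastically dominated by $a\max_{v\in O}\sum_iz_iv_i$.

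The Legendre transform satisfies $\frac1N\sum_i\psi^*(u_i)=\EE\psi^*(\psi'(z))=w-\EE\psi(z)$. Hence
$$
\max_{v\in O}\sum_iz_iv_i\le Nw+\sum_i\bigl(\psi(z_i)-\EE\psi(z)\bigr).
$$
As $\psi$ is $1$-Lipschitz, we obtain for $\beta\in(0,1]$
$$
\frac1N\EE\max_OH\le\frac1{N\beta}\log\EE e^{\beta\max_OH}\le aw-\frac\beta2\Delta+C\beta^2,\qquad \Delta:=\theta-\xi'(q)\Var\psi(z).
$$
The Hermite coefficients $\psi_k$ of $\psi$ vanish for odd $k$. They satisfy $\sum_kk\psi_k^2=q$ and $2\psi_2^2=w^2$. Therefore $\Var\psi(z)\le q/2-(q-w^2)/4$, and
$$
\Delta\ge\sum_p\Bigl(\frac p2-1\Bigr)c_p^2q^p+\frac{\xi'(q)}4(q-w^2).
$$
Both terms are nonnegative. If $\xi(r)\not\equiv r^2$, the first is at least $c\delta^{p_1}$. In every case $q-w^2=\EE(\psi'(z)-wz)^2$ and $|\psi'|\le1$, so
$$
q-w^2\ge\min\Bigl\{q/2,\ \EE\bigl(\sqrt{q/2}\,|z|-1\bigr)_+^2\Bigr\}.
$$
Thus $\Delta$ is bounded below in terms of $\delta$. Taking $\beta=c\Delta$ gives $\EE\max_OH\le N(aw-b)$.

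To pass to the supremum, round each $|u_i|$ up to a multiple of $1/\lceil N^{1/4}\rceil$. By Lemma~\ref{lem:J}(c), this costs at most $CN^{7/8}$. There remain at most $\exp(CN^{1/4}\log(N+1))$ orbits, and each $\max_OH$ is $\sqrt N$-Lipschitz in $g$. So maximizing over the orbits also costs at most $CN^{7/8}$.
\end{proof}

\subsection{Small overlaps}

This subsection is needed only when $c_2=0$. It follows the scheme of \cite{Eld}, with a Gaussian comparison in place of the Parisi formula. Let $T_r=\{\tau\in\DC:\ip\tau\One=rN\}$ and $f^{(r)}=\max_{T_r}H$. Put $\xi_{\rm odd}=\sum_{p\text{ odd}}c_p^2$ and $\Lambda(\lambda)=\log\EE e^{\lambda f(g)}$.

\begin{lemma}\label{lem:slice}
If $\lambda\in(0,1]$, $T_r\neq\emptyset$ and $|r|\ge C/\sqrt N$, then
$$
\EE e^{\lambda f^{(r)}(g)}\le2\exp\bigl(\Lambda(\lambda)-c\lambda Nr^2(|r|+\xi_{\rm odd})\bigr).
$$
\end{lemma}

\begin{proof}
By symmetry assume $r>0$. Let $I$ be a random set of $\lfloor N/2\rfloor$ coordinates. For each $\tau\in T_r$, Chebyshev's inequality shows that both $\sum_I\tau_i$ and $\sum_{I^c}\tau_i$ are at least $rN/4$ with probability at least $1/2$. By permutation symmetry we may then fix $I$. With $D=\{\sigma\in\DC:\sum_{I^c}\sigma_i\ge rN/4\}$ and $h>0$, this gives
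$$
e^{\lambda hrN/4}\,\EE e^{\lambda f^{(r)}}\le2\,\EE\exp\Bigl(\lambda\max_{D}\bigl(H(\sigma)+h\textstyle\sum_I\sigma_i\bigr)\Bigr).
$$
Sign changes inside $I$ preserve $D$ and the law of $H$, so we may insert random signs in the last sum. By Jensen's inequality, we may then replace $h\sum_I\sigma_i$ by $h'\sum_Iz_i\sigma_i$, with independent Gaussians $z_i$ and $h'=h\sqrt{\pi/2}$.

Two points of $D$ have overlap $R\ge-1+r/2$. Hence $1-R\le K(1-\xi(R))$, where $K=8/(r+\xi_{\rm odd})$. Add an independent Gaussian constant to the process to make its variance $N(1+Kh'^2)$; this only increases the expectation. Slepian's lemma now compares it with $\sqrt{1+Kh'^2}\,H$. So the right side is at most $2\exp\Lambda(\lambda\sqrt{1+Kh'^2})$. Finally, $\Lambda'\le CN$ on $[0,2]$, and we take $h=cr/K$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $c_2=0$ and $s_0=0$. Let $R$ be the overlap of two independent samples from $\nu_{s,B_s}$, where $0<s<1$. There are $\delta_0>0$, depending only on $\xi$, and $C_\lambda$, depending only on $\xi$ and $\lambda$, such that
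$$
\EE_\lambda\bigl[|\xi(R)|\mathbf 1_{|R|\le\delta_0}\bigr]\le C_\lambda/N .
$$
\end{lemma}

\begin{proof}
Let $\gamma_s$ be the law of $B_s$ under $\PP$. By symmetry, $\mu(dx)=2^N\nu_{s,x}(\One)\gamma_s(dx)$ is a probability measure, and
$$
\PP_\lambda(R=r)=e^{-\Lambda(\lambda)}\int\nu_{s,x}(T_r)e^{\lambda X_s(x)}\mu(dx)\le e^{-\Lambda(\lambda)}\int\EE e^{\lambda f^{(r)}(x+B_1-B_s)}\mu(dx).
$$
The function $f$ is linear on the convex cone where $\One$ is a maximizer. So $\nu_{s,x}(\One)e^{\lambda X_s(x)}$ is log-concave in $x$ by Pr\'ekopa's theorem. Since $X_s$ is convex, $\mu$ has a log-concave density with respect to $\gamma_s$. For such a measure, with barycenter $\bar x$, Harg\'e's theorem \cite{Har} states that $\int F\,d\mu\le\int F(x+\bar x)\gamma_s(dx)$ for all convex $F$. Therefore
$$
\PP_\lambda(R=r)\le e^{-\Lambda(\lambda)}\,\EE e^{\lambda f^{(r)}(g)}\exp\Bigl(\lambda\max_{\tau\in T_r}\ip{\bar x}{\JJ(\tau)}\Bigr).
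$$
The density of $\mu$ is at most $2^N$, so $|\bar x|^2\le2N\log2$. By permutation symmetry, $\ip{\bar x}{\JJ(\tau)}$ is constant on $T_r$. It thus equals $\ip{\bar x}{\EE\JJ(\tau)}$ for $\tau$ uniform on $T_r$. The overlap of two independent uniform points of $T_r$ has mean $r^2$ and is subgaussian at scale $N^{-1/2}$. Hence $|\EE\JJ(\tau)|^2\le CN(r^{2p_0}+N^{-p_0/2})$. By Lemma~\ref{lem:slice}, for $|r|\ge C/\sqrt N$,
$$
\PP_\lambda(R=r)\le2\exp\Bigl(-\lambda N\bigl[cr^2(|r|+\xi_{\rm odd})-C|r|^{p_0}-CN^{-p_0/4}\bigr]\Bigr).
$$
If $\xi$ is not even, then $p_0\ge3$ and $\xi_{\rm odd}\ge c$; put $r_N=N^{-0.35}$. If $\xi$ is even, then $p_0\ge4$; put $r_N=N^{-0.3}$. For small $\delta_0$ and large $N$, in both cases, $\PP_\lambda(R=r)\le2e^{-c\lambda N^{0.1}}$ whenever $r_N\le|r|\le\delta_0$. For $|r|\le r_N$ we have $|\xi(r)|\le r_N^{p_0}\le1/N$. Sum over the at most $N+1$ values of $r$.
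\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

The claim is trivial for $N<1/\eta$, so assume $N\ge1/\eta$. By Lemma~\ref{lem:tilt}(a), it suffices to show that for every $s\in(s_0,1)$,
\begin{equation}\label{eq:goal}
\PP_\lambda(Q_s\ge\delta)\le\eta^{-4}N^{-2}\,\EE_\lambda\|A_s\|^2 .
\end{equation}
Suppose that \eqref{eq:goal} fails. Let $n$ be a large integer. We will choose $n$, and then $\eta$, at the end. \emph{In this section, $o(1)$ denotes a deterministic quantity bounded in absolute value by $C(n/\delta)^C\eta^c$.} Only finitely many such bounds occur. We may therefore assume that each is as small as needed compared with a fixed power of $\delta/n$.

\subsection*{Step 1: Conditioning on a macroscopic overlap}

Use the variable $x=B_s/\sqrt s$, whose law is $\mu=\varrho_0\gamma$. Let $X(x)=X_s(\sqrt s\,x)/\sqrt s$. We regard $M=\nabla X=M_s$, $A=\nabla^2X=\sqrt sA_s$, $\Sigma=\Sigma_s$ and $Q=Q_s$ as functions of $x$. Take a smooth $\vartheta:\RR\to[0,1]$ that vanishes below $\delta/2$, equals $1$ above $\delta$, and satisfies $|\vartheta'|\le4/\delta$. Define the invariant probability measure
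$$
\rho=\varrho\gamma=Z^{-1}\vartheta(Q)^4\mu,\qquad Z=\EE_\mu\vartheta(Q)^4 .
$$
The failure of \eqref{eq:goal} means that $\EE_\mu\|A_s\|^2\le\eta^4N^2Z$. Recall that $\lambda=\eta$ and $\Sigma\preceq A_s/\lambda$. Moreover,
$$
\nabla\log\varrho=\nabla\log\varrho_0+\frac{8\vartheta'(Q)}{N\vartheta(Q)}AM .
$$
Hence $Q\ge\delta/2$ on the support of $\rho$, and
\begin{equation}\label{eq:basic}
\EE_\rho\|A\|^2+\EE_\rho\|\Sigma\|^2\le2\eta^2N^2,\qquad \EE_\rho|\nabla\log\varrho|^2\le C\delta^{-2}\eta^2N=o(1)N .
\end{equation}

Let $\tau_k=\tr(P_kA)$, and let a superscript $(p)$ denote the $p$-th summand of $\HH$. Integration by parts gives $\EE_\rho\tr A^{(p)}=\EE_\rho\ip{x-\nabla\log\varrho}{M^{(p)}}$. We have $|M^{(p)}|\le c_p\sqrt N$. Also $\ip x{M^{(p)}}\le\max_\sigma\ip x{\JJ(\sigma)^{(p)}}$, and this maximum is $c_p\sqrt N$-Lipschitz with Gaussian mean at most $2c_pN$. By \eqref{eq:ent} and \eqref{eq:basic}, $\EE_\rho\tr A^{(p)}\le Cc_pN$. Invariance then gives $\EE_\rho\tau_k\le C\sum_ppc_p\le C$.

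Since $A\succeq0$, we have $\|AP_k\|^2\le\|A\|\tau_k$. By Cauchy--Schwarz,
$$
\EE_\mu\bigl[\vartheta(Q)^3\|AP_k\|\bigr]\le\bigl(\EE_\mu[\vartheta(Q)^2\|A\|]\bigr)^{1/2}\bigl(Z\,\EE_\rho\tau_k\bigr)^{1/2}\le C\eta\sqrt N\,Z .
$$
Together with Lemma~\ref{lem:tilt}(b), these bounds give, for every $k$,
\begin{equation}\label{eq:row}
\EE_\rho\tau_k\le C,\qquad \EE_\rho\|AP_k\|\le C\sqrt{\eta N},\qquad \EE_\rho|P_k\nabla\log\varrho|=o(1).
\end{equation}

Let $\bar u=\bar u(x)$ minimize $|M-\JJ(u)|$ over $u\in U$; all minimizers below are chosen measurably. When $Q\ge\delta/2$, every $u\in[-1,1]^N\setminus U$ has $|M-\JJ(u)|\ge c\sqrt{\delta N}$. Every $u\in[-1,1]^N$ has $|M-\JJ(u)|\le2\sqrt N$. So the restriction to $U$ costs a factor of at most $C\delta^{-1/2}$, and Lemma~\ref{lem:pure} yields
\begin{equation}\label{eq:ubar}
\EE_\rho|M-\JJ(\bar u)|=o(1)\sqrt N .
\end{equation}
We will reach a contradiction by comparing the energy of $\bar u$ with
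$$
\mathcal E=\EE_\rho\Bigl[\sqrt{\xi'(q(\bar u))}\,w(\bar u)\Bigr].
$$

\subsection*{Step 2: Cavity fields}

Let $S\subset[N]$ be a uniformly random set of size $n$, independent of $x$. Write $x=x_0+y$ with $y=P_Sx$. Let $\tilde\rho$ be the measure under which $x_0$ has the same law as under $\rho$, and $y$ is an independent standard Gaussian vector. From now on, $\EE$ and $\tilde\EE$ denote expectations under $\rho$ and $\tilde\rho$, including the average over $S$.

Apply \eqref{eq:pisier} in the variable $y$ to the functions $\varrho$ and $\varrho M$, and use \eqref{eq:row}. With $M^0=\EE_\rho[M\mid x_0]$, we obtain
\begin{equation}\label{eq:tv}
\|\rho-\tilde\rho\|_{\rm TV}=o(1),\qquad \EE|M-M^0|=o(1)\sqrt N .
\end{equation}
The second bound uses the identity $\varrho(M-M^0)=(\varrho M-\EE_y[\varrho M])-(\varrho-\EE_y\varrho)M^0$, where $\EE_y$ is the Gaussian average over $y$.

Let $u^0=u^0(S,x_0)$ minimize $|M^0-\JJ(u)|$ over those $u\in U$ that vanish on $S$. Setting $n$ coordinates of $\bar u$ to zero moves $\JJ(\bar u)$ by at most $C\sqrt n$. So \eqref{eq:ubar}, \eqref{eq:tv} and Lemma~\ref{lem:J}(b) give
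\begin{equation}\label{eq:u0}
\EE|M-\JJ(u^0)|=o(1)\sqrt N,\qquad \EE|\varsigma\bar u-u^0|=o(1)\sqrt N,
\end{equation}
where $\varsigma$ is a sign with $\JJ(\varsigma\bar u)=\JJ(\bar u)$. For $k\in S$ put
$$
a=\sqrt{\xi'(q(u^0))},\qquad e_k=\partial_k\JJ(u^0)/a,\qquad h_k=\ip y{e_k},\qquad v_k=\ip M{e_k}.
$$
The vectors $e_k$ are orthonormal and do not depend on $y$. Each $e_k$ lies in the range of $P_k$, so $|v_k|\le C$. We claim that
\begin{equation}\label{eq:grad}
\EE\Bigl|P_SM-a\varsigma\sum_{k\in S}\bar u_ke_k\Bigr|=o(1).
\end{equation}
Indeed, let $D=M-\JJ(\bar u)$. Since $|D^{(p)}|\le2c_p\sqrt N$, Cauchy--Schwarz gives
$$
\frac1N\sum_{k=1}^N|P_kD|^2\le\frac1N\sum_pp|D^{(p)}|^2\le\frac{C|D|}{\sqrt N}.
$$
As $D$ does not depend on $S$, we get $\EE|P_SD|=o(1)$. Next, $P_S\JJ(\varsigma\bar u)$ is the change in $\JJ$ when the $S$-coordinates of $\varsigma\bar u$ are raised from zero to their values. By Lemma~\ref{lem:J}(a), it differs from $\sum_{k\in S}\varsigma\bar u_k\partial_k\JJ(u^0)$ by at most $C\sqrt{n/N}\,|\varsigma\bar u-u^0|$. This proves \eqref{eq:grad}. The quantity inside the expectation is at most $Cn$, so \eqref{eq:grad} also holds under $\tilde\EE$, and in $L^2$.

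\subsection*{Step 3: The magnetizations are monotone in the cavity fields}

We work under $\tilde\rho$. Given $(S,x_0)$, let $\Psi(y)=X(x_0+y)$, and let $\bar\Psi(h)$ be its conditional expectation given $h=(h_k)_{k\in S}$. By \eqref{eq:grad}, the component of $\nabla\Psi=P_SM$ orthogonal to the $e_k$ is $o(1)$ in $L^2$. By the Poincar\'e inequality, $\Phi=\Psi-\bar\Psi$ satisfies $\tilde\EE\Phi^2=o(1)$.

Both $\Psi$ and $\bar\Psi$ are convex, and $v_k$ is the derivative of $\Psi$ along $e_k$. Let $\bar v=\nabla\bar\Psi(h)$, and let $\mathbf 1_k$ be the $k$-th coordinate vector of $\RR^S$. Comparing derivatives with difference quotients gives, for $\kappa\in(0,1)$,
$$
|v_k-\bar v_k|\le\partial_k\bar\Psi(h+\kappa\mathbf 1_k)-\partial_k\bar\Psi(h-\kappa\mathbf 1_k)+\frac1\kappa\sum_{j=-1}^1|\Phi(y+j\kappa e_k)| .
$$
Since $|\partial_k\bar\Psi|\le C$, the right side has expectation at most $C\kappa+C(\tilde\EE\Phi^2)^{1/2}/\kappa$. Optimizing $\kappa$ and using \eqref{eq:grad}, we find that $v$, $\bar v$ and $a\varsigma\bar u_S$ agree up to $o(1)$ in $L^2$. Here $\bar u_S=(\bar u_k)_{k\in S}$.

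A signed permutation $\pi$ of $S$ fixes $x_0$ and $u^0$, preserves $X$, and permutes the vectors $\pm e_k$. Thus $\bar\Psi(\pi h)=\bar\Psi(h)$, and convexity gives $\ip{\pi h-h}{\bar v}\le0$. In other words, $\ip h{\bar v}=\max_\pi\ip{\pi h}{\bar v}$. Consequently
$$
\tilde\EE\ip hv\ge\tilde\EE\bigl[a\max_\pi\ip{\pi h}{\bar u_S}\bigr]-o(1).
$$
The quantity $\frac1n\max_\pi\ip{\pi h}{\bar u_S}$ is the integral of the product of the quantile functions of $(|h_k|)_{k\in S}$ and $(|\bar u_k|)_{k\in S}$. It therefore differs from $w(\bar u)$ by at most $d_1+\sqrt{d_2}$. Here $d_1$ is the $1$-Wasserstein distance from the empirical law of the $|h_k|$ to the law of $|z|$. Likewise $d_2\le1$ is the distance from the empirical law of $(|\bar u_k|)_{k\in S}$ to that of $(|\bar u_i|)_{i\le N}$.

The variance bound for empirical distribution functions gives $\tilde\EE d_1\le C/\sqrt n$ and $\EE d_2\le C/\sqrt n$. Using \eqref{eq:tv} and \eqref{eq:u0}, we conclude that
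\begin{equation}\label{eq:mono}
\frac1n\tilde\EE\ip hv\ge\mathcal E-Cn^{-1/4}-o(1).
\end{equation}

\subsection*{Step 4: From correlations to the Hessian}

Put $\iota=\eta^{1/4}+(\EE|M-\JJ(u^0)|/\sqrt N)^{1/2}=o(1)$. Then $\iota\sqrt N\ge1$, and $|M-\JJ(u^0)|\le\iota\sqrt N$ with $\rho$-probability at least $1-\iota$. Fix a smooth $\chi:\RR\to[0,1]$ that equals $1$ on $[0,1]$ and vanishes on $[4,\infty)$. For $k\in S$ set
$$
\zeta_k=\chi\Bigl(\frac{|M-\JJ(u^0)|^2}{\iota^2N}\Bigr)\,\chi\Bigl(\frac{h_k^2}{n^2}\Bigr).
$$
Since $e_k$ and $u^0$ do not depend on $y$, we can integrate by parts along $e_k$:
$$
\EE_\rho\bigl[\zeta_k\ip{e_k}{Ae_k}\bigr]=\EE_\rho\bigl[\zeta_kh_kv_k-v_k\,\partial_{e_k}\zeta_k-\zeta_kv_k\,\partial_{e_k}\log\varrho\bigr].
$$
We have $|\partial_{e_k}\zeta_k|\le C\|AP_k\|/(\iota\sqrt N)+C/n$. By \eqref{eq:row}, the last two terms contribute at most $C/n+o(1)$. The first term is bounded by $Cn$, so we may replace $\rho$ by $\tilde\rho$ in it. Finally, by Cauchy--Schwarz, removing the factors $\zeta_k$ under $\tilde\EE$ costs at most $C/n+o(1)$ on average over $k\in S$. Thus \eqref{eq:mono} gives
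\begin{equation}\label{eq:hess}
\frac1n\EE\sum_{k\in S}\zeta_k\ip{e_k}{Ae_k}\ge\mathcal E-Cn^{-1/4}-o(1).
\end{equation}

\subsection*{Step 5: From the Hessian to the energy}

For $V\in\HH$, let $m(V)\in\BB$ minimize $|V-\JJ(u)|$ over $u\in\BB$. Equivalently, it attains the maximum in
$$
\Gamma(V)=\max_{u\in\BB}\Bigl(\ip V{\JJ(u)}-\tfrac12|\JJ(u)|^2\Bigr).
$$
The function $\Gamma$ is convex, and $\nabla\Gamma(V)=\JJ(m(V))$ almost everywhere. Call $V$ \emph{good} if $m=m(V)$ satisfies
$$
|V-\JJ(m)|\le3\iota\sqrt N,\qquad q(m)\le5/4,\qquad \xi':=\xi'(q(m))\ge\delta/8 .
$$
Let $V$ be good, let $W\in\HH$, and let $\Pi$ be the projection onto $m^\perp$. Test $\Gamma(V\pm rW)$ at the points $u=m\pm r\omega$, where $\omega=\Pi D\JJ(m)^TW/\xi'$. By Lemma~\ref{lem:J}(a),
\begin{align*}
\liminf_{r\to0}&\frac{\Gamma(V+rW)+\Gamma(V-rW)-2\Gamma(V)}{r^2}\\
&\ge2\ip W{D\JJ(m)\omega}-|D\JJ(m)\omega|^2+\ip{V-\JJ(m)}{D^2\JJ(m)[\omega,\omega]}\\
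&\ge(\xi'-C\iota)|\omega|^2\ \ge\ (1-o(1))\,|\Pi D\JJ(m)^TW|^2/\xi' .
\end{align*}
At every other point, the second difference is nonnegative.

Let $Y$ be an independent random vector with a smooth density supported in the unit ball of $\HH$. Put $\bar\Gamma=\EE_Y\Gamma(\cdot+Y)$. From now on write $m=m(M+Y)$, and let $\EE$ include the average over $Y$. Consider the smooth vector field
$$
F(x)=\nabla\bar\Gamma(M(x))=\EE_Y\JJ(m).
$$
By Fatou's lemma, the bound on second differences passes to $\nabla^2\bar\Gamma$. Dropping $\Pi$ changes the resulting quadratic form by a term of rank one. Since $A\succeq0$, we get
$$
\operatorname{div}F=\tr\bigl(\nabla^2\bar\Gamma(M)A\bigr)\ge\EE_Y\Bigl[\mathbf 1_{\{M+Y\text{ good}\}}\frac{1-o(1)}{\xi'(q(m))}\sum_{k=1}^N\ip{\partial_k\JJ(m)}{A\,\partial_k\JJ(m)}\Bigr]-\frac C\delta\|A\| .
$$

Fix $k$ and any $S\ni k$. Suppose that $\zeta_k>0$. Then $|M+Y-\JJ(u^0)|\le3\iota\sqrt N$, and so $|\JJ(m)-\JJ(u^0)|\le6\iota\sqrt N$. By Lemma~\ref{lem:J}, it follows that $M+Y$ is good, that $\xi'(q(m))=a^2+o(1)$, and that $\pm\partial_k\JJ(m)$ is within $o(1)$ of $ae_k$. Both of these vectors lie in the range of $P_k$, on which the quadratic form of $A$ has norm at most $\tau_k$. So the $k$-th term above is at least
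$$
\zeta_k\ip{e_k}{Ae_k}-o(1)\tau_k .
$$
This lower bound holds trivially when $\zeta_k=0$. Average it over $S\ni k$, sum over $k$, and use \eqref{eq:basic}, \eqref{eq:row} and \eqref{eq:hess}. The result is $\EE\operatorname{div}F\ge N(\mathcal E-Cn^{-1/4}-o(1))$. Integration by parts gives $\EE\ip xF=\EE\operatorname{div}F+\EE\ip F{\nabla\log\varrho}$, and the last term is $o(1)N$ by \eqref{eq:basic}. Hence
\begin{equation}\label{eq:lower}
\frac1N\EE H(m;x)\ge\mathcal E-Cn^{-1/4}-o(1).
\end{equation}

\subsection*{Step 6: The contradiction}

We have $|\JJ(m)-\JJ(\bar u)|\le2|M-\JJ(\bar u)|+2$. By \eqref{eq:ubar} and Lemma~\ref{lem:J}(b), there is $\kappa=o(1)$ such that, with probability at least $1-\kappa$, one has $|\varsigma m-\bar u|\le\kappa\sqrt N$ for a sign $\varsigma$ with $\JJ(\varsigma m)=\JJ(m)$.

The suprema in Lemmas~\ref{lem:J}(c) and~\ref{lem:rs}, and also $\sup_\BB|H|$, are $C\sqrt N$-Lipschitz functions of $x$. By \eqref{eq:ent} and \eqref{eq:basic}, they are within $o(1)N$ of their Gaussian means in $L^2(\rho)$. In particular $\EE\sup_\BB|H|^2\le CN^2$, which controls the exceptional event. Therefore
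$$
\frac1N\EE H(m;x)\le\frac1N\EE H(\bar u;x)+o(1)\le\mathcal E-b+o(1).
$$
Comparing with \eqref{eq:lower}, we obtain
$$
b\le Cn^{-1/4}+C(n/\delta)^C\eta^c .
$$
This is false if we take $n=\lceil C'b^{-4}\rceil$ and then $\eta=(\delta/n)^{C'}/C'$, for a large enough constant $C'$. So \eqref{eq:goal} holds. If $b\ge c\delta^C$, then $\eta\ge c\delta^C$ as well, with new constants. \qed

\section{Proofs of the theorems}

Proposition~\ref{prop:key} gives $\int_{s_0}^1\EE_\lambda Q_s\,ds\le(1-s_0)\delta+\eta^{-4}/N$. By Lemma~\ref{lem:tilt}(c), for every $\delta\in(0,1)$ and $t>0$,
\begin{equation}\label{eq:upper}
\varphi_N(t)\le\delta+\frac{\eta(\delta)^{-4}}{N(1-e^{-t})},\qquad \Var f(g)\le\delta N+\eta(\delta)^{-4}.
\end{equation}
In the other direction, the following bound shows that noise of order $1/N$ does not produce chaos.

\begin{lemma}\label{lem:stable}
For all $t\ge0$, $\ \varphi_N(t)\ge2^{-1-100Nt}$.
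\end{lemma}

\begin{proof}
Let $\sigma=\sigma^*(g)$, $\sigma'=\sigma^*(g^t)$ and $\Delta=f(g)-H(\sigma';g)\ge0$. Then $\EE\Delta=(1-e^{-t})\EE f\le t\,\EE f$. For a further independent copy $g''$ and $\theta>0$,
$$
f(g+\theta g'')\ge f(g)-\Delta+\theta\max\{H(\sigma;g''),H(\sigma';g'')\}.
$$
The left side has mean $\sqrt{1+\theta^2}\,\EE f$. Hence $\EE|\JJ(\sigma)-\JJ(\sigma')|\le\sqrt{2\pi}\,(t/\theta+\theta/2)\EE f$. Take $\theta=\sqrt{2t}$. Since $\EE f\le N\sqrt{2\log2}$ and $1-\xi(R_t)\le|\JJ(\sigma)-\JJ(\sigma')|/\sqrt N$, we get $1-\varphi_N(t)\le5\sqrt{Nt}$. Thus $\varphi_N(t)\ge1/2$ for $t\le1/(100N)$. For larger $t$, use log-convexity and $\varphi_N(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poly}]
Here $\eta(\delta)\ge c\delta^C$. In \eqref{eq:upper}, take $\delta=(Nt)^{-\alpha}$ and $\delta=N^{-\alpha}$ respectively, with $\alpha>0$ small. The cases $Nt\le1$ and $N=1$ are trivial.
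\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
The lower bound follows from Lemma~\ref{lem:stable} and from \eqref{eq:cov} with $t=\infty$.

For the upper bounds take $s_0=0$. Let $R^{(s)}$ be the overlap of two independent samples from $\nu_{s,B_s}$, so that $\EE_\lambda Q_s=\EE_\lambda\xi(R^{(s)})$. The $p_0$-block of the second moment of $\JJ(\sigma)$ gives
\begin{equation}\label{eq:moment}
c_{p_0}^4\,\EE_\lambda\bigl[(R^{(s)})^{2p_0}\mid B_s\bigr]\le\frac{\|\Sigma_s+M_s\otimes M_s\|^2}{N^2}\le\frac{2\|A_s\|^2}{\lambda^2N^2}+2Q_s^2 .
\end{equation}
We combine Lemma~\ref{lem:small}, Markov's inequality for the event $|R^{(s)}|>\delta_0$, and the bound $Q_s^2\le\delta Q_s+\mathbf 1_{Q_s\ge\delta}$. This yields
$$
\EE_\lambda Q_s\le\frac{C_\lambda}N+C_1\Bigl(\frac{\EE_\lambda\|A_s\|^2}{\lambda^2N^2}+\delta\,\EE_\lambda Q_s+\PP_\lambda(Q_s\ge\delta)\Bigr),
$$
where $C_1\ge1$ depends on neither $\lambda$ nor $\delta$. Choose $\delta=1/(2C_1)$ and $\lambda=\eta(\delta)$, and integrate over $s$. Lemma~\ref{lem:tilt}(a) and Proposition~\ref{prop:key} give
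\begin{equation}\label{eq:final}
N\int_0^1\EE_\lambda Q_s\,ds\le C .
\end{equation}
Both upper bounds now follow from Lemma~\ref{lem:tilt}(c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (iii) implies (ii), and (ii) implies (i) by Lemma~\ref{lem:stable}. By \eqref{eq:upper}, (i) implies (ii). It remains to deduce (iii) from (i).

Suppose first that $c_2>0$. Every moment $\EE R_t^p$ is nonnegative, because the Ornstein--Uhlenbeck semigroup is positive semidefinite. Hence $c_2^2\,\EE R_t^2\le\varphi_N(t)$, and (iii) follows from (ii).

Suppose now that $c_2=0$. Keep $\lambda$ and $s_0=0$ from the previous proof, and put $s=e^{-t}$. The moment $\EE_\lambda(R^{(s)})^{2p_0}$ is nondecreasing in $s$, since it is the expected squared norm of a martingale. By \eqref{eq:moment} and \eqref{eq:final}, its integral over $[0,1]$ is at most $C/N$. Therefore, for every $\eps>0$,
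$$
\PP_\lambda\bigl(|R^{(s)}|>\eps\bigr)\le\frac{C\eps^{-2p_0}}{N(1-s)} .
$$
Realize $(g,g^t)$ as the endpoints of two conditionally independent continuations of $B$ after time $s$. Tilting the law of this triple by the density
$$
\exp\bigl(\lambda f(g)+\lambda f(g^t)-\lambda X_s(B_s)-\Lambda(\lambda)\bigr)
$$
turns $R_t$ into $R^{(s)}$. The relative entropy of the original law with respect to the tilted one is
$$
\Lambda(\lambda)+\lambda\EE X_s(B_s)-2\lambda\EE f\le2\bigl(\Lambda(\lambda)-\lambda\EE f\bigr)\le C,
$$
by Jensen's inequality, \eqref{eq:final} and Lemma~\ref{lem:tilt}(c). The entropy inequality now gives
$$
\PP(|R_t|>\eps)\le\frac{C}{\log\bigl(c\,\eps^{2p_0}N(1-e^{-t})\bigr)}
$$
whenever the denominator is positive. Under (i) the right side tends to zero, which proves (iii).
\end{proof}

\end{document}
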